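\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\sH}{\mathsf H}
\newcommand{\sB}{\mathsf B}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sz}{\mathsf z}
\newcommand{\sm}{\mathsf m}
\newcommand{\su}{\mathsf u}
\newcommand{\sw}{\mathsf w}
\newcommand{\so}{\mathsf o}
\newcommand{\sh}{\mathsf h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

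\begin{document}

\title[Following metastable states past marginality]{Metastable states of mixed spherical spin glasses\\ are not lost under slow cooling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the adiabatic limit of Langevin dynamics for mixed spherical spin glasses of one-step type, started from the Gibbs measure between the static and dynamical temperatures. The dynamics follows the solution of Barrat, Franz and Parisi until that solution becomes marginal. It then continues to arbitrarily low temperature along an explicit branch, on which the overlap with the initial configuration is constant. This solves the problem of vanishing states posed by Sun, Crisanti, Krzakala, Leuzzi and Zdeborov\'a, and refutes the predicted loss of correlation. We also prove that slow annealing from a uniform start goes strictly beyond the Cugliandolo--Kurchan threshold energy.
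\end{abstract}
\maketitle

\section{Introduction}

Below its dynamical temperature, the Gibbs measure of a mean-field glass splits into exponentially many metastable states. The problem of \emph{state following} is to describe what happens to a system prepared in one of them when the temperature is varied slowly, at a rate independent of the system size. We solve it for a standard class of spherical models.

For $x,y\in\R^N$ put $\ip xy=N^{-1}x\cdot y$, $|x|^2=\ip xx$ and $\Sp(\rho)=\{x:|x|^2=\rho\}$. Let $H$ be the centered Gaussian polynomial with
\begin{equation}
\E H(x)H(y)=N\nu(\ip xy),\qquad \nu(s)=\sum_{\ell=2}^d\gamma_\ell^2s^\ell .
\end{equation}
The Gibbs measure at inverse temperature $\beta$ has density $e^{\beta H}/Z_\beta$ with respect to the uniform law on $\Sp(1)$. Given a schedule $\beta(t)$, we consider the Langevin dynamics on $\Sp(1)$,
\begin{equation}\label{eq:langevin}
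dx_t=\beta(t)\nabla_{\rm sp}H(x_t)\,dt+\sqrt2\,dB^{\rm sp}_t ,
\end{equation}
and the observables $E_N(t)=H(x_t)/N$ and $C_N(t,s)=\ip{x_t}{x_s}$. Higher energy is thus favored, and the limit $N\to\infty$ is always taken first. The static threshold $\beta_c$ is the largest $\beta$ for which $N^{-1}\log Z_\beta\to\beta^2\nu(1)/2$ in probability. The dynamical threshold is given by
\begin{equation}\label{eq:betad}
\beta_d^2=\inf_{0<s<1}\frac{s}{(1-s)\nu'(s)} .
\end{equation}
Writing $D(s)=\nu''(s)^{-1/2}$, we assume throughout:
\begin{quote}
{\bf (A)} $\nu$ is not a monomial, the infimum in \eqref{eq:betad} is attained, and $D$ is convex on $(0,\infty)$.
\end{quote}
Convexity of $D$ is the usual criterion for at most one step of replica symmetry breaking. Assumption (A) holds for every non-pure mixture with degrees in $\{3,\ldots,8\}$. In particular it covers the $3+4$ model, on which most of the physics literature is based.

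In a pure model, homogeneity lets one follow a state to zero temperature \cite{BBM}. For mixed models, Barrat, Franz and Parisi \cite{BFP} identified the followed state with a secondary minimum of the Franz--Parisi potential \cite{FP}. They found that states prepared near $\beta_d$ become unstable on cooling, and proposed an aging solution beyond that point (see also \cite{CCGR,ZK}). Sun, Crisanti, Krzakala, Leuzzi and Zdeborov\'a \cite{SCKLZ} then discovered that, at a lower temperature, both the secondary minimum and the aging solution cease to exist. They concluded that the dynamics would decorrelate completely from its starting point. They could not predict its energy, and singled this out as an important open problem \cite[Section 4.4]{SCKLZ}. The same obstruction appears in the work of Folena, Franz and Ricci-Tersenghi \cite{FFR1,FFR2}, who observed numerically that mixed models can retain memory and pass the threshold energy of Cugliandolo and Kurchan \cite{CK}.

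On the rigorous side, the limiting equations for \eqref{eq:langevin} at constant temperature were derived in \cite{BDG} for a start independent of $H$. Dembo and Subag extended them to starts near a critical point \cite{DS1} and to Gibbs starts \cite{DS2}. The long time analysis in \cite{DGM,DS1} is complete at high temperature, and \cite[Section 2]{DS1} discusses heuristically the localized solutions, with or without aging, expected at low temperature. Sellke \cite{Se} showed that pure models reach the threshold energy in the limit of low temperature. Annealed dynamics is known to sample the Gibbs measure in part of the range $\beta<\beta_d$ \cite{HMRW}. None of these results follows a state of a mixed model into its marginal phase.

To state our result, fix $\beta_0\ge\beta_d$ and let $q_0$ be the largest solution in $(0,1)$ of $\beta_0^2(1-s)\nu'(s)=s$. Set
\begin{equation}
r_c(s)=\sqrt{s-\frac{\nu'(s)}{\nu''(s)}},\qquad 
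\Lambda(s)=\frac{r_c(s)\sqrt{\nu''(s)}}{\nu'(r_c(s))},\qquad q_1=\sup\{s\ge q_0:\Lambda(s)\le\beta_0\}.
\end{equation}
For $q_0\le s\le q_1$, let $(r_*(s),\chi_*(s))$ be the unique solution with $r>0$ and $0<\chi\le D(s)$ of
\begin{equation}\label{eq:RS}
r=\beta_0\chi\nu'(r),\qquad s=r^2+\chi^2\nu'(s),
\end{equation}
and let $e_*(s)=\beta_0\nu(r_*(s))+\chi_*(s)\nu'(s)$. This is the replica symmetric solution of \cite{BFP}. For $s>q_1$ we continue it by
\begin{equation}\label{eq:marg}
r_*(s)=r_*(q_1),\qquad \chi_*(s)=D(s),\qquad e_*(s)=e_*(q_1)+\int_{q_1}^s\sqrt{\nu''(u)}\,du .
\end{equation}
For $\beta\ge\beta_0$, let $q=q(\beta)\in[q_0,1)$ solve $\beta(1-q)=\chi_*(q)$. Section \ref{sec:branch} shows that all these objects are well defined. Finally, put
\begin{equation}
\theta_\rho(s)=\nu(\rho)-\nu(s)-\nu'(s)(\rho-s),\qquad \cE(\beta)=e_*(q)+\beta\theta_1(q),
\end{equation}
and let $c_\beta$, which decreases from $1$ to $q(\beta)$, be the solution of
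\begin{equation}\label{eq:cbeta}
c'(\tau)=-1-\int_0^\tau\Big[\frac1{1-q}+\beta^2\big(\nu'(c(u))-\nu'(q)\big)\Big]c'(\tau-u)\,du,\qquad c(0)=1 .
\end{equation}

\begin{theo}\label{thm:main}
Assume {\rm(A)} and $\beta_d<\beta_0\le\beta_c$, and draw $x_0$ from the Gibbs measure at $\beta_0$. For every Lipschitz schedule with $\beta(0)=\beta_0$, the functions $E_N$ and $C_N$ converge pointwise in probability to non-random limits $E$ and $C$.

For any $V<\infty$ and $\eps>0$ there exist $v>0$ and $t_0<\infty$ with the following property. If $\beta(\cdot)\ge\beta_0$, $|\dot\beta|\le v$ and $\int_0^\infty|\dot\beta|\,dt\le V$, then for all $t\ge t_0$,
\begin{equation}\label{eq:main}
\big|E(t)-\cE(\beta(t))\big|+\big|C(t,0)-r_*(q(\beta(t)))\big|+\sup_{0\le\tau\le1/\eps}\big|C(t+\tau,t)-c_{\beta(t)}(\tau)\big|\le\eps .
\end{equation}
\end{theo}

Since $r_*\ge q_0>0$, the state is never lost, however low the temperature and however long one waits. The schedule need not be monotone, so the evolution is also reversible. The marginal branch \eqref{eq:marg} is reached at a positive temperature exactly when $\beta_0<\Lambda(1)$, which holds for all $\beta_0$ close enough to $\beta_d$.

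Our second result concerns simulated annealing. When $\beta_0=\beta_d$ we have $q_1=q_0$, and we write $\cE_d$ for the corresponding function $\cE$. With $q=q(\beta)$, the threshold energy of \cite{CK} at $\beta>\beta_d$ is
\begin{equation}\label{eq:th}
\cE_{\rm th}(\beta)=e_{\rm th}(q)+\beta\theta_1(q),\qquad e_{\rm th}(s)=D(s)\Big[\nu'(s)+\Big(\frac{\nu''(s)}{\nu'(s)}-\frac1s\Big)\nu(s)\Big].
\end{equation}

\begin{theo}\label{thm:SA}
Assume {\rm(A)}, fix $\bar\beta>\beta_d$ and let $x_0$ be uniform. For every $\eps>0$ there is $v>0$ such that, for any schedule increasing from $0$ to $\bar\beta$ with $\dot\beta\le v$, the limit $E$ of $E_N$ satisfies
\[
\liminf_{t\to\infty}E(t)\ge\cE_d(\bar\beta)-\eps .
\]
Moreover, $\cE_d(\bar\beta)>\cE_{\rm th}(\bar\beta)$.
\end{theo}

\begin{remark}
For $\nu(s)=(s^3+s^4)/2$ one has $1/\beta_d\approx0.8052$, $1/\Lambda(1)\approx0.7983$ and $1/\beta_c\approx0.7621$. The example of \cite{SCKLZ} is $1/\beta_0=0.805$. That state becomes marginal at temperature $0.7525$, and its static continuation disappears at $0.4794$. Theorem \ref{thm:main} shows that the overlap with $x_0$ stays at about $0.617$ at every temperature below $0.7525$. As $\bar\beta\to\infty$, the two energies in Theorem \ref{thm:SA} tend to about $1.6964$ and to $71/42\approx1.6905$.
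\end{remark}

\begin{remark}
We do not treat an abrupt quench in a mixed model, for which we refer to the predictions in \cite{FFR1,LCLR}. We also do not prove a matching upper bound in Theorem \ref{thm:SA}, nor decide whether aging takes place on the marginal branch.
\end{remark}

The proof does not solve the two-time equations. It uses the free energy of the law of $x_t$ given $H$. Dissipation is bounded, so a slowly driven system is nearly at rest most of the time, and we classify such resting systems. The main difficulty is that on the marginal branch the system might trade energy for entropy among its many substates. We exclude this by a virtual process. It moves the substates, with their entropy, to a larger sphere at the initial temperature, and then shrinks that sphere back. The second law for this process gives the sharp bound of Proposition \ref{prop:free}.

Several ingredients come from earlier work. The use of entropy production to obtain the fluctuation-dissipation theorem is due to \cite{CDK}. The Hilbert space of Section \ref{sec:hilbert} repackages state evolution \cite{AMS,HS2}, in the spirit of the tree expansions of \cite{JP}. The energy gain $\int\sqrt{\nu''}$ is that of Subag's algorithm \cite{Su1}, and Proposition \ref{prop:energy} is a version of the algorithmic bound of Huang and Sellke \cite{HS1}. Proposition \ref{prop:rest}(c) is related to their result that stable optima are hard to find \cite{HS4}. Lemma \ref{lem:replica} adapts Subag's multi-replica argument \cite{Su2}.

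Section \ref{sec:branch} analyzes the branch. Section \ref{sec:main} deduces both theorems from Propositions \ref{prop:rest}, \ref{prop:energy} and \ref{prop:free}, which are proved in Sections \ref{sec:rest}, \ref{sec:energy} and \ref{sec:free}.

\section{The followed branch}\label{sec:branch}

Let $\lambda(s)=s\nu''(s)/\nu'(s)$, which is strictly increasing because $\nu$ is not a monomial. For $0\le s<\rho$ define
\begin{equation}
f_{b,\rho}(s)=\frac1{b(\rho-s)}+b\big(\nu'(\rho)-\nu'(s)\big),\qquad 
\cT_{b,\rho}(s,e)=be+\frac12\log(\rho-s)+\frac{b^2}2\theta_\rho(s).
\end{equation}
Here $\cT$ is the Thouless--Anderson--Palmer (TAP) free energy on $\Sp(\rho)$ of a state whose center has squared norm $s$ and energy $e$. Note that $f'_{b,\rho}(s)$ has the sign of $D(s)-b(\rho-s)$.

\begin{lem}\label{lem:branch}
Let $\beta_0\ge\beta_d$.
\begin{enumerate}
\item[(i)] $D'>-\beta_0$ on $[q_0,\infty)$, and $D(q_0)\ge\beta_0(1-q_0)$ with equality iff $\beta_0=\beta_d$. The ratio $D(s)/(1-s)$ has positive derivative on $[q_0,1)$. For $s>q_0$ we have $(1-s)\lambda(s)<1$ and $\Lambda'(s)>0$.
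\item[(ii)] Let $s\ge q_0$, $0<\chi\le D(s)$ and $r=\sqrt{s-\chi^2\nu'(s)}$. Then $\beta_0\chi\nu'(r)\ge r$ iff $s\le q_1$ and $\chi\ge\chi_*(s)$, and equality holds only at $\chi=\chi_*(s)$. The branch is smooth on $[q_0,q_1]$, with $r_*(q_0)=q_0$ and $\chi_*(q_0)=\beta_0(1-q_0)$. If $q_1<\infty$ then $r_*(q_1)=r_c(q_1)$. Further, $q_1>q_0$ iff $\beta_0>\beta_d$.
\item[(iii)] On $[q_0,\infty)$ the function $r_*$ is non-decreasing and $\chi_*'>-\beta_0$. On $[q_0,1)$ the ratio $\chi_*(s)/(1-s)$ increases from $\beta_0$ to $\infty$ with positive derivative. (Derivatives at $q_1$ are one-sided.)
\item[(iv)] Let $f=f_{\beta,1}$ and $q=q(\beta)$. Then $f'>0$ on $(q,1)$, and $f'(q)>0$ if $q<q_1$. If $q\ge q_1$ and $q>q_0$, then $f>f(q)$ on $[0,q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The function $D$ is analytic, convex and not affine, hence strictly convex. Let $G(s)=s/(1-s)-\beta_0^2\nu'(s)$. Its derivative has the sign of $D(s)-\beta_0(1-s)$, and $G(0)=G(q_0)=0$. So $G'$ is negative on a single interval, with right endpoint $s_2\le q_0$, and $s_2=q_0$ iff $G\ge0$, that is, iff $\beta_0=\beta_d$. This gives the claims on $D$.

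In particular $g(s)=(1-s)^2\nu''(s)$ decreases on $[q_0,1)$, and $g(q_0)\le\beta_0^{-2}$. For $q_0<s<1$ it follows that
\[
\nu'(s)=\frac{q_0}{\beta_0^2(1-q_0)}+\int_{q_0}^s\frac{g(u)\,du}{(1-u)^2}>\frac{s\,g(s)}{1-s}.
\]
Thus $(1-s)\lambda(s)<1$, or equivalently $r_c(s)<s$. This is trivial for $s\ge1$. Since $(r_c^2)'=\nu'\nu'''/(\nu'')^2>0$, we get
\[
(\log\Lambda)'(s)=\frac{s\nu'''(s)}{2r_c^2\nu''(s)}\Big(1-\frac{\lambda(r_c)}{\lambda(s)}\Big)>0 .
\]

(ii) Let $A(\chi)=\beta_0\chi\nu'(r)/r$. Then $A(0+)=0$, $A(D(s))=\beta_0/\Lambda(s)$ and
\begin{equation}\label{eq:A}
\chi\,\partial_\chi\log A=\frac{s}{r^2}\Big(1-\chi^2\nu''(s)\frac{\lambda(r)}{\lambda(s)}\Big).
\end{equation}
As $\chi$ increases, $r$ decreases, and $A$ is strictly increasing once $r\le s$. While $r>s$ we have $A<1$. Indeed, in that range $q_0<r<1$, so $G(r)>0$, and $A\ge1$ would imply $\chi^2>r(1-r)/\nu'(r)$. By convexity of $\nu'$ and (i), this would give the contradiction
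\[
s-r^2=\chi^2\nu'(s)>r(1-r)-(1-r)\lambda(r)(r-s)>s-r^2 .
\]
Hence $A=1$ has at most one root, and has one iff $\Lambda(s)\le\beta_0$. At $s=q_0$ the root is $\beta_0(1-q_0)$, which equals $D(q_0)$ iff $\beta_0=\beta_d$. When $\beta_0>\beta_d$, the expression \eqref{eq:A} is positive at every root, which gives smoothness.

(iii) Differentiating \eqref{eq:RS} yields
\[
1-\chi^2\nu''(s)=2s\frac{r'}{r}\Big(1-\chi^2\nu''(s)\frac{\lambda(r)}{\lambda(s)}\Big),\qquad -\frac{\chi'}{\chi}=(\lambda(r)-1)\frac{r'}r .
\]
Since $r\le s$, we have $0\le r'/r\le1/(2s)$. Also $(\lambda(s)-1)\chi^2\nu'(s)\le r^2$. Therefore
\[
-\chi'\le \frac{r^2}{2s\chi\nu'(s)}=\frac{\beta_0\,r\nu'(r)}{2s\nu'(s)}\le\frac{\beta_0}2 .
\]
Beyond $q_1$ we use (i). Integrating gives $\chi_*(s)\ge\beta_0(1-s)$, and the last claim follows.

(iv) The claims on $f'$ follow from (i). In the last case, $q$ is the larger zero of the convex function $D(s)-\beta(1-s)$. So on $[0,q]$ the function $f$ either decreases, or first increases and then decreases. It remains to note that $f(0)-f(q)=\beta\nu'(q)[1-(1-q)\lambda(q)]>0$.
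\end{proof}

From \eqref{eq:RS} and \eqref{eq:marg} one finds that $e_*'=\frac12(\chi_*^{-1}+\chi_*\nu'')$. On the other hand, for any differentiable $e(\cdot)$ and with $\chi=b(\rho-s)$,
\begin{equation}\label{eq:dT}
\frac{d}{ds}\cT_{b,\rho}(s,e(s))=b\Big[e'(s)-\frac{\chi^{-1}+\chi\nu''(s)}2\Big],\qquad 
\partial_b\cT=e+b\theta_\rho(s),\qquad \partial_\rho\cT=\frac b2f_{b,\rho}(s).
\end{equation}
Consequently, with $\cT_0=\cT_{\beta_0,1}(q_0,e_*(q_0))$,
\begin{equation}\label{eq:Phi}
\Phi(\beta):=\cT_{\beta,1}\big(q(\beta),e_*(q(\beta))\big)-\cT_0=\int_{\beta_0}^\beta\cE(b)\,db,\qquad \cE(\beta_0)=\beta_0\nu(1).
\end{equation}
We write $\mu_*(\beta)=f_{\beta,1}(q(\beta))$. When $q_1<\infty$, we extend the marginal formula to all $s\ge q_0$ by
\[
\hat e(s)=e_*(q_1)+\int_{q_1}^s\sqrt{\nu''(u)}\,du .
\]
Since $e_*'\ge\sqrt{\nu''}$, we have $\hat e\ge e_*$, with equality on $[q_1,\infty)$.

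\begin{lem}\label{lem:th}
For every $\beta>\beta_d$ we have $\cE_d(\beta)>\cE_{\rm th}(\beta)$.
\end{lem}

\begin{proof}
Let $X(s)=D(s)(\lambda(s)-1)/s$, so that $e_{\rm th}=D\nu'+X\nu$. At $q_0$ we have $D=\beta_d(1-q_0)$ and $X=\beta_d$, hence $e_{\rm th}(q_0)=e_*(q_0)$. A computation gives $X'=-(\lambda+1)(X+D')/s$, and thus
\[
e_{\rm th}'-\sqrt{\nu''}=(X+D')\Big(\nu'-\frac{(\lambda+1)\nu}{s}\Big).
\]
The second factor is negative by the Cauchy--Schwarz inequality, as $\nu$ is not a monomial. The first factor is positive. Indeed, the line $L(u)=D(s)+X(s)(s-u)$ satisfies $\int_0^sL^{-2}=\nu'(s)=\int_0^sD^{-2}$, whereas $X(s)\le-D'(s)$ would put $L$ strictly below $D$ on $(0,s)$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:SA}}\label{sec:main}

We work with the planted Hamiltonian
\begin{equation}\label{eq:planted}
H(x)=H^\circ(x)+\alpha N\nu(\ip x\sigma),
\end{equation}
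where $H^\circ$ is the centered model and $\sigma$ is independent and uniform on $\Sp(1)$. For Theorem \ref{thm:main} we take $\alpha=\beta_0$ and $x_0=\sigma$. Then, given $H$, the point $x_0$ has the Gibbs law at $\beta_0$. For Theorem \ref{thm:SA} we take $\alpha=0$ and $\beta_0=\beta_d$.

We use the standard bound $\|\nabla^jH\|_{\rm op}\le K_NN^{1-j/2}$ for $j\le3$ on any fixed ball. Here $K_N=K_N(H)$ has exponential moments of all orders bounded in $N$, and is bounded by a constant outside an event of probability $e^{-cN}$.

\subsection{A Hilbert space for the limit $N\to\infty$}\label{sec:hilbert}
Let $\cS$ be a real Hilbert space, whose elements we call seeds. Let $\cH=\cH(\cS)$ be the Hilbert space obtained by iterating
\[
\cH=\cS\oplus U\Big(\bigoplus_{\ell=2}^d{\rm Sym}^{\ell-1}\cH\Big)
\]
from $\cS$ and completing, where $U$ is an isometry. It is an orthogonal sum of tensor spaces indexed by finite rooted trees, with one factor $\cS$ for each leaf. Set $\varphi(\sx)=\bigoplus_\ell\sqrt\ell\,\gamma_\ell\,\sx^{\otimes(\ell-1)}$, with differential $\varphi'(\sx)$. Then
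\begin{equation}\label{eq:phi}
\ip{\varphi(\sx)}{\varphi(\sy)}=\nu'(\ip\sx\sy),\qquad \varphi'(\sx)^*\varphi(\sy)=\nu''(\ip\sx\sy)\,\sy .
\end{equation}
For a closed subspace $\cS'\subset\cS$, the projection $P$ onto $\cH(\cS')$ satisfies
\begin{equation}\label{eq:P}
PU\varphi(\sx)=U\varphi(P\sx),\qquad \varphi'(\sx)^*U^*\sy=\varphi'(P\sx)^*U^*\sy\in P\cH\quad\text{for }\sy\in P\cH .
\end{equation}
Fix a unit seed, also denoted $\sigma$, and define $\sH(\sx)=\ip{\sx}{U\varphi(\sx)}+\alpha\nu(\ip\sx\sigma)$. Its gradient is
\begin{equation}\label{eq:grad}
\nabla\sH(\sx)=U\varphi(\sx)+\varphi'(\sx)^*U^*\sx+\alpha\nu'(\ip\sx\sigma)\sigma .
\end{equation}

A random vector in $\R^N$ is \emph{elementary} if it is built from $\sigma$ and independent standard Gaussian vectors by finitely many linear combinations and applications of $\nabla H$. The recipe must not depend on $N$. Its \emph{image} is built in $\cH$ by the same recipe, from orthonormal seeds and $\nabla\sH$. A Brownian motion $B_t$ then has image $\sB_t=\mathbf 1_{[0,t]}$ in a new copy of $L^2(\R_+)\subset\cS$.

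A random vector $x$ is \emph{admissible}, with image $\sx$, if two conditions hold. All moments of $|x|$ are bounded in $N$. For each $\eps>0$ there is an elementary $y$, with image $\sy$, such that $|\sx-\sy|\le\eps$ and $\P(|x-y|>\eps)\to0$.

A \emph{run} is a diffusion on $\Sp(\rho(t))$, driven by a new Brownian motion, of the form
\begin{equation}\label{eq:run}
dx_t=\nabla_{\rm sp}W_t(x_t)\,dt+\sqrt2\,dB_t^{\rm sp}+\frac{\dot\rho}{2\rho}x_t\,dt,\qquad W_t(x)=b(t)H(m+x)-a_t\cdot x .
\end{equation}
Here $b\ge0$ and $\rho>0$ are Lipschitz, $x_0$ and $m$ are admissible, and $a_t$ is a combination of finitely many admissible vectors with Lipschitz coefficients. A \emph{Langevin run} has $m=a=0$.

\begin{prop}\label{prop:image}
For admissible $x,y$ we have $\ip xy\to\ip\sx\sy$ and $H(x)/N\to\sH(\sx)$ in $L^1$, and $\nabla H(x)$ is admissible with image $\nabla\sH(\sx)$. Each point of a run is admissible. With $\mathsf W_t$ the analogue of $W_t$, its image solves
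\begin{equation}\label{eq:image}
d\sx_t=\Big[\nabla\mathsf W_t(\sx_t)-\frac{\ip{\nabla\mathsf W_t(\sx_t)}{\sx_t}+1-\dot\rho/2}{\rho}\,\sx_t\Big]dt+\sqrt2\,d\sB_t .
\end{equation}
For a Langevin run, $\E[x_t\,|\,H,x_0]$ is admissible with image $P\sx_t$, where $P$ is the projection associated with the seeds used before the run. If $x_0$ is $\sigma$ or uniform, then $E_N(t)$ and $C_N(t,s)$ converge with exponentially high probability.
\end{prop}

\begin{proof}
We use state evolution with auxiliary Gaussian vectors \cite[Section 2.2 and Appendix A]{HS2}, which extends \cite{AMS}, and only for linear maps. In that case it states the following. Suppose that
\[
y_k=g_k+\sum_{j<k}R_{kj}w_j,\qquad w_k=\nabla H^\circ(y_k)-\sum_{j<k}R_{kj}\nu''(Q_{kj})y_j,
\]
where the $g_k$ are combinations of the auxiliary vectors and $Q_{kj}=\lim\ip{y_k}{y_j}$. Then all inner products converge in probability, with $\ip{w_k}{w_j}\to\nu'(Q_{kj})$ and $\ip{w_k}{g_j}\to0$. By \eqref{eq:phi} and \eqref{eq:grad}, this says that $w_k$ has image $U\varphi(\sy_k)$. The planted term adds a convergent multiple of $\sigma$ to the gradient, and $H(x)=\int_0^1x\cdot\nabla H(sx)\,ds$. This proves the first claims for elementary vectors. The derivative bounds extend them to admissible vectors.

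In ambient coordinates, a run solves the analogue of \eqref{eq:image} up to two errors. One is a drift of size $O(1/N)$. The other is a martingale whose total quadratic variation is $O(t)$, so its normalized norm is small with exponentially high probability. By Gronwall's lemma, the run is close to an Euler scheme whose scalar coefficients are read from \eqref{eq:image}. The iterates of this scheme are elementary, and their images converge to the solution of \eqref{eq:image} as the mesh tends to zero.

For a start at $\sigma$ or a uniform start, the observables of the scheme are $O(N^{-1/2})$-Lipschitz functions of the Gaussian data on a set of probability $1-e^{-cN}$. They therefore concentrate exponentially. Finally, $\E[x_t|H,x_0]$ is approximated by an average of many independent continuations. Their images have the same projection $P\sx_t$ and mutually orthogonal remainders.
\end{proof}

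\subsection{Free energy and resting sequences}
For a random vector $z$, let $h(z|\cdot)$ be $N^{-1}$ times its conditional differential entropy, minus $\frac12\log(2\pi e)$. For $x\in\Sp(\rho)$, let $g$ be an independent standard Gaussian vector and put
\[
h(x|\cdot)=h(|g|x\,|\,\cdot)=\tfrac12\log\rho-N^{-1}\E\,{\rm KL}\big({\rm law}(x|\cdot)\,\|\,{\rm uniform}\big).
\]
Let $\varrho$ be the density of ${\rm law}(x|H)$ with respect to the Gibbs measure on $\Sp(\rho)$ at inverse temperature $b$. The free energy, dissipation and Lagrange multiplier of $x$ are
\[
F(x)=\frac bN\E H(x)+h(x|H),\qquad I_N(x)=\E|\nabla_{\rm sp}\log\varrho(x)|^2,\qquad 
\mu_N(x)=\frac{\E\ip{\nabla H(x)}x+1/b}{\rho}.
\]
We set $I=\liminf_NI_N$ and $\mu=\lim_N\mu_N$. Along a Langevin run, the Fokker--Planck equation gives the second law
\begin{equation}\label{eq:second}
\frac{d}{dt}F(x_t)=\dot b\,\frac{\E H(x_t)}N+\dot\rho\,\frac{b\mu_N(x_t)}2+I_N(x_t).
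\end{equation}
By Fatou's lemma, a bound on $\int I_N\,dt$ along a subsequence of $N$ is also a bound on $\int I\,dt$. At $(b,\rho)=(\beta_0,1)$, the Gibbs variational principle gives
\begin{equation}\label{eq:F0}
F(x)\le F_0:=N^{-1}\E\log Z_{\beta_0}.
\end{equation}

A sequence of admissible points $x^n$ with parameters $(b_n,\rho_n)\to(b,\rho)\in(0,\infty)^2$ is \emph{resting} if $I(x^n)\to0$. We then let $x_t^n$ be the Langevin run from $x^n$ with the parameters frozen, and $m_T^n=\E[x^n_T|H,x^n]$. The next proposition holds for any mixture, without (A).

\begin{prop}\label{prop:rest}
Along a subsequence of a resting sequence, $\sH(\sx^n_t)\to E$, $\mu(x_t^n)\to\mu$ and $\ip{\sx^n_{t+\tau}}{\sx^n_t}\to c(\tau)$, locally uniformly and with limits independent of $t$. The function $c$ decreases to some $p\in[0,\rho)$. With $\chi=b(\rho-p)$, the following hold.
\begin{enumerate}
\item[(a)] We have $\mu=f_{b,\rho}(p)<f_{b,\rho}(s)$ for $p<s<\rho$, and $\chi\le D(p)$. The function $c$ is the unique solution with $c(0)=\rho$ of
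\begin{equation}\label{eq:c}
c'(\tau)=-1-\int_0^\tau\big[b\mu-b^2\nu'(\rho)+b^2\nu'(c(u))\big]c'(\tau-u)\,du .
\end{equation}
\item[(b)] There is $r$ such that $|\lim_n\ip{\sx^n_\tau}\sigma-r|^2\le c(2\tau)-p$ for all $\tau$. As $n\to\infty$ and then $T\to\infty$, the vector $\sm=\sm^n_T$ satisfies
\[
|\sm|^2\to p,\quad \ip\sm\sigma\to r,\quad \sH(\sm)\to e:=E-b\theta_\rho(p),\quad \big|\nabla\sH(\sm)-(\chi^{-1}+\chi\nu''(p))\sm\big|\to0 .
\]
The relation between $E$ and $e$ holds for each homogeneous part of $\sH$ separately.
\item[(c)] If $\chi<D(p)$, then $r=\alpha\chi\nu'(r)$, $p=r^2+\chi^2\nu'(p)$ and $e=\alpha\nu(r)+\chi\nu'(p)$.
\end{enumerate}
\end{prop}

We always pass to such a subsequence, and call $p$ its \emph{plateau}. The sequence is \emph{stable} if $\chi<D(p)$ and \emph{marginal} if $\chi=D(p)$. Since $\nu'(p)\le p\nu''(p)$, a stable sequence with $r=0$ has $p=0$. For marginal sequences we have the following two bounds.

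\begin{prop}\label{prop:energy}
Let $\alpha=\beta_0>\beta_d$ and $q_1<1$. There is $c_0>0$ such that any marginal resting sequence with $q_0\le p<1$ and $r\ge r_c(q_0)$ satisfies
\[
r=r_c(z)\quad\text{for some }z\in[q_0,p],\qquad e\le\hat e(p)-c_0(z-q_1)^2 .
\]
\end{prop}

\begin{prop}\label{prop:free}
Let $\alpha=\beta_0>\beta_d$ and $q_1<1$, or let $\alpha=0$ and $\beta_0=\beta_d$. Any marginal resting sequence at $(\beta,1)$ with $p\ge q_0$ satisfies
\begin{equation}\label{eq:free}
\limsup_{n\to\infty}\limsup_{N\to\infty}\big[F(x^n)-F_0\big]\le\cT_{\beta,1}(p,\hat e(p))-\cT_0-(\beta-\beta_0)\big(\hat e(p)-e\big).
\end{equation}
\end{prop}

The last term of \eqref{eq:free} is linear in the energy deficit. This is what allows a Gronwall argument.

\begin{lem}\label{lem:rigid}
Let $\alpha=\beta_0>\beta_d$ and $\bar\beta<\infty$. There exist $\delta>0$ and $K<\infty$ with the following property. Suppose that a resting sequence at $(\beta,1)$, with $\beta\in[\beta_0,\bar\beta]$ and $q=q(\beta)$, satisfies for some $w\ge0$
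\[
|\mu-\mu_*(\beta)|\le\delta,\qquad |r-r_*(q)|\le\delta,\qquad \liminf_n\liminf_N\big[F(x^n)-F_0\big]\ge\Phi(\beta)-w .
\]
Then $|E-\cE(\beta)|\le Kw$. If $w=0$, then also $\mu=\mu_*(\beta)$ and $r=r_*(q)$.
\end{lem}

\begin{proof}
First, $|p-q|\to0$ uniformly as $\delta\to0$. Indeed, by Proposition \ref{prop:rest}(a), a limit point $(\beta,p)$ satisfies $f_{\beta,1}(p)=\mu_*(\beta)$ and $f_{\beta,1}\ge\mu_*(\beta)$ on $[p,1)$. Lemma \ref{lem:branch}(iv) then forces $p=q$.

Suppose the sequence is stable. Then $(r,\chi)$ solves \eqref{eq:RS} at $s=p$, with $r>0$. If $p\ge q_0$, Lemma \ref{lem:branch}(ii) gives $\chi=\chi_*(p)$. Hence $p=q$, and all the quantities lie exactly on the branch. The case $p<q_0$ is impossible for small $\delta$. By \eqref{eq:A}, the branch extends uniquely to a neighborhood of $q_0$, and there $\chi_*(s)/(1-s)<\beta_0$ for $s<q_0$.

Suppose now that the sequence is marginal. Then $D(p)/(1-p)=\beta=\chi_*(q)/(1-q)$. So either $p=q\ge q_1$, or $p<q_1$ and $q_1-p$ tends to zero with $\delta$. For small $\delta$, in both cases $q_1<1$, the difference $\beta-\beta_0$ is bounded below, and Propositions \ref{prop:energy} and \ref{prop:free} apply. If $p\ge q_1$, they give
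\[
c_0(z-q_1)^2\le e_*(q)-e=\cE(\beta)-E\le w/(\beta-\beta_0),
\]
as required.

If $p<q_1$, regard $p$ as a function of $\beta\le\beta_1:=D(q_1)/(1-q_1)$, and put $\hat\cE(\beta)=\hat e(p)+\beta\theta_1(p)$. The functions $\hat\cE$ and $\cE$ are smooth to the left of $\beta_1$. At $\beta_1$ they have the same value, and the same derivative $\theta_1(q_1)$. Hence $\hat\cE-\cE=O((q_1-p)^2)$. By \eqref{eq:dT}, it follows that $\cT_{\beta,1}(p,\hat e(p))-\cT_0=\Phi(\beta)+O((q_1-p)^3)$. Since $z\le p$, the two propositions now give
\[
c_0(q_1-p)^2\le\hat e(p)-e\le\frac{w+O((q_1-p)^3)}{\beta-\beta_0}.
\]
For small $\delta$, both $(q_1-p)^2$ and $\hat e(p)-e$ are therefore $O(w)$. Thus $w>0$ and $|E-\cE(\beta)|=O(w)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The planted law $\P_{\rm pl}$ has density $Z_{\beta_0}/\E Z_{\beta_0}$ with respect to the law $\P$ in the theorem. So, for any event $A$ and $\eps>0$,
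\[
\P(A)\le\P\big(Z_{\beta_0}<e^{-\eps N}\E Z_{\beta_0}\big)+e^{\eps N}\P_{\rm pl}(A).
\]
Since $\beta_0\le\beta_c$, the exponential convergence in Proposition \ref{prop:image} transfers to $\P$, with the same limits. We may thus work with \eqref{eq:planted}. Let $\delta$ and $K$ be as in Lemma \ref{lem:rigid} for $\bar\beta=\beta_0+V$.

A \emph{cycle} is a schedule with values in $[\beta_0,\bar\beta]$ and total variation at most $2V$, which starts at $\beta_0$ and eventually equals $\beta_0$. For a cycle, let
\[
Y(t)=\int_0^t|E(s)-\cE(\beta(s))|\,|\dot\beta(s)|\,ds .
\]
Since $F(x_0)=F_0$, we get from \eqref{eq:Phi}, \eqref{eq:second} and \eqref{eq:F0} that
\begin{equation}\label{eq:cycle}
\liminf_N[F(x_t)-F_0]\ge\Phi(\beta(t))-Y(t),\qquad \int_0^\infty I(x_t)\,dt\le Y(\infty).
\end{equation}

Consider cycles $\beta_n$ with speeds $v_n\to0$. Call times $s_n\to\infty$ \emph{quiet} if $\int_{s_n-L}^{s_n}I\,dt\to0$ for every $L$. For each $L$ we can then find times $s_n-L+o(1)$ at which $I\to0$. Along a subsequence, they define a resting sequence. By Gronwall's lemma for \eqref{eq:image}, its frozen continuation approximates the actual dynamics on bounded time intervals. Hence its $E$, $\mu$ and $c$ are the limits of $E(s_n)$, $\mu(x_{s_n})$ and $C(s_n+\cdot,s_n)$. Its $r$ equals $\lim_\tau\lim_nC(s_n+\tau,0)$, which does not depend on $L$. Letting $L\to\infty$ in Proposition \ref{prop:rest}(b) shows that $r=\lim_nC(s_n,0)$. So Lemma \ref{lem:rigid} applies, with $w=\limsup Y(s_n)$, at any quiet times for which
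\[
\Delta(s_n):=\max\big\{|\mu(x_{s_n})-\mu_*(\beta(s_n))|,\ |C(s_n,0)-r_*(q(\beta(s_n)))|\big\}\le\delta .
\]

\emph{Step 1: if $v_n\to0$ and $Y_n(\infty)\to0$, then the branch is followed.}
For the constant schedule, $I=0$ and $\mu=f_{\beta_0,1}(0)=f_{\beta_0,1}(q_0)$. By Proposition \ref{prop:rest}(a), $C(\tau,0)$ then decreases to $q_0$. Fix $\tau_0$ such that $C(\tau_0,0)<q_0+\delta$ for this schedule.

Let $s_n$ be the first time after $\tau_0$ at which $\Delta=\delta$ for the $n$th cycle. On bounded intervals the dynamics converges to that of the constant schedule, so $s_n\to\infty$. By \eqref{eq:cycle}, every sequence of finite times tending to infinity is quiet. If $s_n$ were finite infinitely often, Lemma \ref{lem:rigid} with $w=0$ would give $\Delta(s_n)\to0$, a contradiction. Thus $\Delta<\delta$ on $[\tau_0,\infty)$ for all large $n$. Applying the lemma again, the left side of \eqref{eq:main} tends to zero along any times tending to infinity. Here we use that \eqref{eq:c} reduces to \eqref{eq:cbeta} when $\mu=\mu_*(\beta)$.

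In particular, there is $\eta>0$ such that $\Delta<\delta$ on $[\tau_0,\infty)$ for every cycle with $v\le\eta$ and $Y(\infty)\le\eta$.

\emph{Step 2: if $v_n\to0$ and $Y_n(\infty)\le\eta$, then $Y_n(\infty)\to0$.}
Let $L_n=v_n^{-1/4}$. Discard the times $s\le L_n$, and those for which $\int_{s-L_n}^sI\,dt>1/L_n$. By \eqref{eq:cycle}, the discarded set has length at most $L_n+\eta L_n^2$. Its measure under $|\dot\beta_n|\,ds$ therefore tends to zero. Any sequence of the remaining times is quiet. By Lemma \ref{lem:rigid} and a subsequence argument, uniformly over these times,
\[
|E(s)-\cE(\beta_n(s))|\le KY_n(s)+o(1).
\]
Since $E$ is uniformly bounded, Gronwall's lemma gives $Y_n(\infty)\le e^{2KV}o(1)$.

\emph{Step 3: removing the a priori bound.}
Given a schedule as in the theorem and $t\ge0$, form a cycle by following it up to time $t$ and then returning to $\beta_0$ at speed $v$. Let $Y^{(t)}$ be the value of $Y(\infty)$ for this cycle. It is continuous in $t$, and $Y^{(0)}=0$. By Step 2, when $v$ is small no cycle has $Y(\infty)=\eta$. Hence $Y^{(t)}<\eta$ for all $t$. Using Step 2 again, $\sup_tY^{(t)}\to0$ as $v\to0$, uniformly over schedules. Step 1, applied to the cycle that turns back at time $t+1/\eps$, now gives \eqref{eq:main}. \qed

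\subsection{Proof of Theorem \ref{thm:SA}}
The strict inequality is Lemma \ref{lem:th}. Set $\cE_d(\beta)=\beta\nu(1)$ for $\beta\le\beta_d$, which makes $\cE_d$ continuous, and let
\[
w(t)=\int_0^t\big[\cE_d(\beta)-E\big]\dot\beta\,ds,\qquad w^\circ(t)=\int_0^t\big[\beta\nu(1)-E\big]\dot\beta\,ds .
\]
Since $F(x_0)=0$ and $F\le\bar\beta^2\nu(1)/2$, the total dissipation is bounded. So $I\le\sqrt v$ outside a set of times of $\dot\beta\,ds$-measure $O(\sqrt v)$. At such times the conclusions for resting sequences hold up to errors $o(1)$ as $v\to0$, uniformly for $\beta$ bounded away from zero. Since $\alpha=0$, each resting sequence is marginal or has $p=0$.

By \eqref{eq:second}, $\liminf_NF(x_t)\ge\beta^2\nu(1)/2-w^\circ$. Apply the Gibbs variational principle and Jensen's inequality to the potentials $\beta H+sH$ and $\beta H+s\,x\cdot\nabla H$, and optimize over $s\in\R$. This gives, for a constant $K$,
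\begin{equation}\label{eq:quad}
(E-\beta\nu(1))^2+(\mu-f_{\beta,1}(0))^2\le Kw^\circ .
\end{equation}

Fix a small $\delta>0$. For $\beta\le\beta_d-\delta$, a marginal plateau $p$ is bounded away from zero, and
\[
\beta\big[f_{\beta,1}(p)-f_{\beta,1}(0)\big]=\frac p{1-p}-\beta^2\nu'(p)\ge(\beta_d^2-\beta^2)\nu'(p).
\]
So, as long as $w^\circ$ is below a constant depending on $\delta$, \eqref{eq:quad} forces resting sequences to have $p=0$ and $E=\beta\nu(1)$. An initial interval of small $\beta$ contributes arbitrarily little to $w^\circ$. By continuity, $w^\circ=o(1)$ when $\beta$ reaches $\beta_d-\delta$. Next, \eqref{eq:quad} gives $dw^\circ\le\sqrt{Kw^\circ}\,d\beta$. Hence $w^\circ\le K\delta^2+o(1)$ when $\beta$ reaches $\beta_d+\delta$. At that time $w\le\delta\,\omega(\delta)+o(1)$, where $\omega(0+)=0$.

For $\beta\ge\beta_d+\delta$, Lemma \ref{lem:branch}(iv) and Proposition \ref{prop:rest}(a) show that resting sequences are marginal with $p=q(\beta)$. Also $F_0\le\beta_d^2\nu(1)/2$, so $\liminf_N[F(x_t)-F_0]\ge\Phi(\beta)-w$. For resting sequences, Proposition \ref{prop:free} therefore yields
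\begin{equation}\label{eq:SA}
\cE_d(\beta)-E\le\frac{w}{\beta-\beta_d}.
\end{equation}
It follows that $w/(\beta-\beta_d)$ increases by at most $o(1)$ during the rest of the schedule. Thus $w(\infty)/(\bar\beta-\beta_d)\le\omega(\delta)+o(1)$.

Finally, fix the schedule. The total dissipation is finite, so any times $t_n\to\infty$ are within $o(1)$ of times at which $I\to0$. Since $E$ is uniformly continuous, \eqref{eq:SA} bounds $\cE_d(\bar\beta)-\liminf_tE(t)$ by $\omega(\delta)+o(1)$. Take $\delta$ small and then $v$ small. \qed

\section{Proof of Proposition \ref{prop:rest}}\label{sec:rest}

We first identify the response function in $\cH$.

\begin{lem}\label{lem:resp}
Let $\sx_t$ be the image of a Langevin run with constant $\rho$, and let $P$ be as in Proposition \ref{prop:image}. Put $C(t,u)=\ip{\sx_t}{\sx_u}$, and let $R$ solve
\begin{equation}\label{eq:R}
\partial_tR(t,s)=-b(t)\mu(t)R(t,s)+\int_s^t\Sigma(t,u)R(u,s)\,du,\qquad R(s,s)=1,
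\end{equation}
where $\Sigma(t,u)=b(t)b(u)\nu''(C(t,u))R(t,u)$. Then, for some $\so_t\in P\cH$,
\begin{equation}\label{eq:decomp}
\sx_t=\so_t+\int_0^tR(t,u)\big[b(u)U\varphi(\sx_u)\,du+\sqrt2\,d\sB_u\big].
\end{equation}
If $\alpha=0$ and $\sx_0$ is a seed, then $\so_t$ is a multiple of $\sx_0$.
\end{lem}

\begin{proof}
Equation \eqref{eq:R} is solved globally by Picard iteration, as in \cite{DGM}. Let $A_t=\varphi'(\sx_t)^*U^*$. This operator annihilates seeds, preserves $P\cH$ by \eqref{eq:P}, and maps $U\varphi(\sx_u)$ to $\nu''(C(t,u))\sx_u$. Define $\so$ by $\so_0=\sx_0$ and
\[
\dot\so_t=b\big[(A_t-\mu)\so_t+\alpha\nu'(\ip{\sx_t}\sigma)\sigma\big]+\int_0^t\Sigma(t,u)\so_u\,du .
\]
Let $\sw_t$ be the difference of the two sides of \eqref{eq:decomp}. By \eqref{eq:grad} and \eqref{eq:image}, it solves $\dot\sw_t=b(A_t-\mu)\sw_t+\int_0^t\Sigma(t,u)\sw_u\,du$ with $\sw_0=0$. So it vanishes.
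\end{proof}

\subsection{Stationarity and the fluctuation-dissipation theorem}
Let $\cL$ be the generator of the frozen run, and $g_t(x)=\E[x_t|H,x_0=x]$. The Bakry--\'Emery estimates \cite{BGL} give $\|\nabla g_t\|_{\rm op}\le e^{K't}$, where $K'=O(K_N)$. They also show that, given $H$, the dissipation grows by at most a factor $e^{2K't}$ in time $t$. In this subsection, $o(1)$ means an error that vanishes as $N\to\infty$ along a subsequence realizing $I(x^n)$ and then $n\to\infty$, locally uniformly in time.

Integrate by parts against the Gibbs measure and apply the Cauchy--Schwarz inequality. For a scalar function $\psi$ with $|\nabla\psi|$ bounded in terms of $K_N$ and time, we get $N^{-1}\E\,\cL\psi(x_s)=o(1)$. Similarly,
\begin{equation}\label{eq:ibp}
\E\ip{g_u}{\cL g_t}(x_s)=-N^{-1}\E\,{\rm Tr}\big(\nabla g_u\nabla g_t^{\mathsf T}\big)(x_s)+o(1).
\end{equation}
The scalar estimate shows that the mean of each homogeneous part of $H/N$ is asymptotically constant in $s$, and hence so is $\mu$. It shows the same for $\Gamma_s(t,u)=\E\ip{g_t(x_s)}{g_u(x_s)}$. The right side of \eqref{eq:ibp} is symmetric in $(t,u)$, so $\Gamma_s(t,u)=\Gamma_s(t+u,0)+o(1)$.

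The images $\sx^n_t$ are uniformly $\frac12$-H\"older in $t$. Along a subsequence, with $\sm_t=P\sx^n_t$, we therefore have
\begin{equation}\label{eq:clones}
\ip{\sx^n_{t+\tau}}{\sx^n_t}\to c(\tau),\qquad Q(t,u):=\ip{\sm_t}{\sm_u}\to c(t+u).
\end{equation}
In particular $c\ge0$. The response functions converge to the solution $R(t-s)$ of the limit of \eqref{eq:R}, and $R>0$ because $\nu''(c)\ge0$.

The martingale representation $x_t=g_t(x_0)+\sqrt2\int_0^t\nabla g_{t-u}(x_u)\,dB_u$ and \eqref{eq:ibp}, with $g_0$ the identity, give
\[
\E\ip{x_t}{B_s}=\frac{\sqrt2}N\int_0^s\E\,{\rm Tr}\,\nabla g_{t-u}(x_u)\,du=\sqrt2\,[c(t-s)-c(t)]+o(1).
\]
By \eqref{eq:decomp}, the left side converges to $\sqrt2\int_0^sR(t-u)\,du$. Hence $R=-c'$, and $c$ decreases strictly to some $p\in[0,\rho)$.

\subsection{Proof of (a)}
Integrating \eqref{eq:R} gives
\begin{equation}\label{eq:intR}
R(\tau)=1-b\mu(\rho-c(\tau))+b^2\int_0^\tau\nu''(c(u))R(u)\big(\rho-c(\tau-u)\big)\,du .
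\end{equation}
After an integration by parts this is \eqref{eq:c}, whose solution is unique by Gronwall's lemma. As $\tau\to\infty$, the right side of \eqref{eq:intR} tends to $\chi[f_{b,\rho}(p)-\mu]$. This limit must vanish because $R$ is integrable. Replacing $c(\tau-u)$ by $c(\tau)$ in \eqref{eq:intR} gives
\[
0<R(\tau)\le b(\rho-c(\tau))\big[f_{b,\rho}(c(\tau))-\mu\big].
\]
So $f_{b,\rho}>\mu$ on $(p,\rho)$. Hence $f'_{b,\rho}(p)\ge0$, which means that $\chi\le D(p)$.

\subsection{Proof of (b)}
By \eqref{eq:clones}, $|\sm_T|^2\to c(2T)$, and $\lim_n|\sm_t-\sm_u|^2\le c(2t)-p$ for $u\ge t$. Since $\ip{\sx_t}\sigma=\ip{\sm_t}\sigma$, this gives the claims on $p$ and $r$.

Insert \eqref{eq:decomp} and its projection into $\sH$ and $\nabla\sH$. By \eqref{eq:P}, the terms containing $\so_T$ cancel, as do the planted terms. We obtain
\begin{align*}
\sH(\sx_T)-\sH(\sm_T)&=b\int_0^TR(T,u)\big[\nu'(C(T,u))-\nu'(Q(T,u))\big]\,du,\\
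P\nabla\sH(\sx_T)-\nabla\sH(\sm_T)&=b\int_0^TR(T,u)\big[\nu''(C(T,u))-\nu''(Q(T,u))\big]\sm_u\,du .
\end{align*}
The first identity also holds degree by degree. Let $n\to\infty$ and then $T\to\infty$. Since $R=-c'$, the first right side tends to $b\int_p^\rho(\nu'(s)-\nu'(p))\,ds=b\theta_\rho(p)$. The second equals
\[
\big[b(\nu'(\rho)-\nu'(p))-\chi\nu''(p)\big]\sm_T+o(1).
\]
Projecting \eqref{eq:image} gives $\dot\sm_t=b[P\nabla\sH(\sx_t)-\mu\sm_t]$. This derivative is uniformly continuous in $t$, while the increments of $\sm_t$ after time $T$ tend to zero. Hence $\dot\sm_T\to0$. Together with $\mu=f_{b,\rho}(p)$, this gives the claim on $\nabla\sH(\sm)$.

\subsection{Proof of (c)}
The claim is trivial if $p=0$, so let $p>0$. Identify $\cS$ with the constant functions in $L^2([0,1];\cS)$, and let $P_a$ be the projection onto $\cH(L^2([0,a];\cS))$. Decompose $\sw\in\cH(\cS)$ by the number of leaves, as $\sw=\sum_{j\ge1}\sw_j$. Then
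\begin{equation}\label{eq:poincare}
|P_a\sw|^2=\sum_{j\ge1}a^j|\sw_j|^2,\qquad\text{and so}\qquad |(1-P_a)\sw|^2\ge(1-a)|\sw|^2 .
\end{equation}

Let $\eps$ bound the errors in (b) for $\sm=\sm^n_T$. Put $\Gamma=\chi^{-1}+\chi\nu''(p)$ and $\sh=\alpha\nu'(\ip\sm\sigma)\sigma$. For small $\delta$ and $\eps\le\delta^2$, choose $a$ so that $\su=(1-P_a)\sm$ has norm $\delta$. The operator $S=U\varphi'(P_a\sm)$ maps $(1-P_a)\cH$ into itself. On that space,
\[
S^*S=\nu''(|P_a\sm|^2)=\nu''(p)+O(\delta^2),
\]
and $S^*$ annihilates seeds. By \eqref{eq:P} and Taylor's formula,
\[
(1-P_a)U\varphi(\sm)=S\su+O(\delta^2),\qquad (1-P_a)\varphi'(\sm)^*U^*\sm=S^*\su+O(\delta^2).
\]
So (b) yields $(\Gamma-S-S^*)\su=(1-P_a)\sh+O(\delta^2)$. Now
\[
\chi(\Gamma-S-S^*)=(1-\chi S^*)(1-\chi S)+O(\delta^2),
\]
and $\|\chi S\|$ is bounded away from $1$ by stability. Inverting the first factor gives
\begin{equation}\label{eq:factor}
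(1-\chi S)\su=\chi(1-P_a)\sh+O(\delta^2).
\end{equation}
Taking norms shows that $\sqrt{1-a}\ge c\delta$ for small $\delta$. Moreover, \eqref{eq:factor} says that $\sw=\sm-\chi(U\varphi(\sm)+\sh)$ satisfies $|(1-P_a)\sw|=O(\delta^2)$. By \eqref{eq:poincare}, $|\sw|=O(\delta)$. Hence $\sw\to0$ as $n\to\infty$ and then $T\to\infty$. Computing $\ip\sm\sigma$, $|\sm|^2$ and $\sH(\sm)$ from this relation proves (c). \qed

\section{Proof of Proposition \ref{prop:energy}}\label{sec:energy}

We use the following consequence of strong topological trivialization \cite[Theorems 1.5 and 1.6]{HS3}. Consider a spherical model on $\Sp(1)$ whose mixture $\xi$ has positive terms of degrees $1,2,3$ and satisfies $\xi'(1)>\xi''(1)$. For each $\eps>0$ there is $\delta>0$ such that, with probability tending to one, every point with $|\nabla_{\rm sp}H|\le\delta$ has $\ip{\nabla H(x)}x$ within $\eps$ of $\pm(\xi'(1)+\xi''(1))/\sqrt{\xi'(1)}$.

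By marginality and Proposition \ref{prop:rest}(b), $\nabla\sH(\sm)-2\sqrt{\nu''(p)}\,\sm\to0$. This excludes $r^2=p$, because $\nabla\sH(r\sigma)$ has the nonzero component $U\varphi(r\sigma)$ orthogonal to $\sigma$.

Suppose that $r_c(p)<r<\sqrt p$. On the band $\{r\sigma+y:\ y\perp\sigma,\ |y|^2=p-r^2\}$, the Hamiltonian is, up to an additive constant, a spherical model with mixture $\xi(s)=\nu(r^2+(p-r^2)s)-\nu(r^2)$. The inequality $r>r_c(p)$ is exactly $\xi'(1)>\xi''(1)$. The nearest point of the band to $m^n_T$ is an approximate critical point, to arbitrary accuracy. Its radial derivative is arbitrarily close to
\[
2(p-r^2)\sqrt{\nu''(p)}=2\sqrt{\xi''(1)}<\frac{\xi'(1)+\xi''(1)}{\sqrt{\xi'(1)}} ,
\]
which is a contradiction. Since $r_c$ is increasing, we conclude that $r=r_c(z)$ for some $z\in[q_0,p]$.

To bound the energy we may perturb $\sm$ slightly, so that $|\sm|^2=p$ and $\ip\sm\sigma=r$ exactly. Let $\sy=\sm-r\sigma$ and $\sw=U\varphi(\sm)$, so that $\sH(\sm)=\beta_0\nu(r)+\ip\sy\sw$. With $P_a$ as in \eqref{eq:poincare}, let $s(a)=r^2+|P_a\sy|^2$. This function increases continuously from $r^2$ to $p$. Since $|P_a\sm|^2=ar^2+|P_a\sy|^2$, we have
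\[
|P_a\sw|^2=\nu'(|P_a\sm|^2)\le\nu'(s(a)),
\]
with equality at $a=1$. Let $\zeta(s)=D(\max(s,z))$, which is non-increasing. The Cauchy--Schwarz inequality on the increments of $P_a$, followed by an integration by parts, gives
\begin{align*}
\ip\sy\sw&\le\frac12\int_0^1\Big[\frac{ds(a)}{\zeta(s(a))}+\zeta(s(a))\,d|P_a\sw|^2\Big]\\
&\le\frac12\zeta(r^2)\nu'(r^2)+\frac12\int_{r^2}^p\Big(\frac1\zeta+\zeta\nu''\Big)ds
=D(z)\nu'(z)+\int_z^p\sqrt{\nu''(s)}\,ds .
\end{align*}
The last step uses $z-r^2=D(z)^2\nu'(z)$. Thus $e\le\hat e(p)+\Psi(z)-e_*(q_1)$, where
\[
\Psi(z)=\beta_0\nu(r_c(z))+D(z)\nu'(z)+\int_z^{q_1}\sqrt{\nu''(s)}\,ds .
\]
We have $\Psi(q_1)=e_*(q_1)$ and $\Psi'=r_c'\,\nu'(r_c)(\beta_0-\Lambda)$. By Lemma \ref{lem:branch}, $\Lambda$ is increasing, with $\Lambda(q_1)=\beta_0$ and $\Lambda'(q_1)>0$. Hence $\Psi(z)\le e_*(q_1)-c_0(z-q_1)^2$ on $[q_0,1]$. \qed

\section{Proof of Proposition \ref{prop:free}}\label{sec:free}

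We begin with a bound on larger spheres at the initial temperature. By Lemma \ref{lem:branch}(iii), the function $\rho_*(s)=s+\chi_*(s)/\beta_0$ is strictly increasing on $[q_0,\infty)$, and $\rho_*(q_0)=1$.

\begin{lem}\label{lem:shrink}
Let $s\ge q_0$ and $\rho=\rho_*(s)$. At inverse temperature $\beta_0$, every admissible $x\in\Sp(\rho)$ satisfies
\[
\limsup_N[F(x)-F_0]\le\cT_{\beta_0,\rho}(s,e_*(s))-\cT_0 .
\]
\end{lem}

\begin{proof}
Consider a resting sequence at $(\beta_0,\rho_*(u))$, where $u\ge q_0$. We claim that its plateau satisfies $p\le u$. Suppose that $p>u$. If the sequence is marginal, then $\chi=D(p)\ge\chi_*(p)$. If it is stable, then $r\ne0$, so Proposition \ref{prop:rest}(c) gives $\alpha=\beta_0$ and $|r|\le\beta_0\chi\nu'(|r|)$. By Lemma \ref{lem:branch}(ii), again $\chi\ge\chi_*(p)$. In both cases $\rho_*(u)=p+\chi/\beta_0\ge\rho_*(p)$, a contradiction. By Proposition \ref{prop:rest}(a), it follows that
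\begin{equation}\label{eq:pressure}
\mu\le f_{\beta_0,\rho_*(u)}(u).
\end{equation}

Start a Langevin run at $x$, with $b=\beta_0$, and decrease the squared radius from $\rho$ to $1$ at a small constant speed $v$. We may restrict to those $N$ for which $F(x)-F_0$ is above a fixed constant. By \eqref{eq:second} and \eqref{eq:F0}, the total dissipation is then bounded uniformly in $v$. Hence $I\le\sqrt v$ outside a fraction $O(\sqrt v)$ of the time. At these times \eqref{eq:pressure} holds up to an error that vanishes uniformly as $v\to0$. Using \eqref{eq:second} and \eqref{eq:F0} once more, and letting $v\to0$,
\[
\limsup_N[F(x)-F_0]\le\int_{q_0}^s\frac{\beta_0}2f_{\beta_0,\rho_*(u)}(u)\,d\rho_*(u).
\]
By \eqref{eq:dT}, the right side is the stated bound.
\end{proof}

The next lemma says that, once the center of a state is known approximately, the remaining free energy is at most the TAP value.

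\begin{lem}\label{lem:replica}
Let $x\in\Sp(1)$ be admissible, let $x_T$ be its continuation at a fixed inverse temperature $b$, and let $m=\E[x_T|H,x]$. Let $z$ be conditionally independent of $x_T$ given $(H,x)$. Suppose that a bounded function $\hat m$ of $(H,z)$ satisfies $\limsup_N\E|m-\hat m|^2\le\eps^2$. Then
\[
\limsup_N\Big[\frac bN\E H(x_T)+h(x_T|H,z)\Big]\le\cT_{b,1}\big(|\sm|^2,\sH(\sm)\big)+\omega(\eps).
\]
Here $\omega(0+)=0$, uniformly in $x$ and $T$, for $b$ bounded and $|\sm|$ bounded away from $1$.
\end{lem}

\begin{proof}
Write $p=|\sm|^2$. Given $(H,z)$, draw $k$ independent copies $(x^i,y^i)$ of $(x,x_T)$, independently of $\sigma$. Let $m^i$ be the corresponding means, each of which is within $\eps+o(1)$ of $\hat m$ in $L^2$. Given $H$, $z$, $\sigma$ and all the $x^i$, the $y^i$ are independent with means $m^i$. By the local Poincar\'e inequality \cite{BGL}, their covariance matrices have operator norm at most $2Te^{2K'T}$.

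Let $Q$ be the Gram matrix of the $y^i$, and $\bar y$ their average. As $N\to\infty$, we have in $L^1$, for $i\ne j$,
\[
Q_{ij}=p+O(\eps),\qquad \ip{y^i}\sigma=\ip{\bar y}\sigma+O(\eps),\qquad H(\bar y)/N=\sH(\sm)+O(\eps+k^{-1/2}).
\]
Let $X=\sum_i[H^\circ(y^i)-H^\circ(\bar y)]$. For fixed $(y^i)$ this is a centered Gaussian variable, whose variance $NV(Q)$ depends only on $Q$. When all off-diagonal entries of $Q$ equal $p$, convexity of $\nu$ on $[0,1]$ gives
\[
V(Q)=k\nu(1)+k(k-1)\nu(p)-k^2\nu\Big(p+\frac{1-p}k\Big)\le k\theta_1(p).
\]

For $k$ independent uniform points, the off-diagonal entries of $Q$ have density $c_{N,k}(\det Q)^{(N-k-1)/2}$, where $c_{N,k}$ is at most polynomial in $N$. So the function
\[
\Xi=bX-\frac{b^2}2NV(Q)-\frac{N-k-1}2\log\det Q
\]
satisfies $\E\int e^{\Xi}\le N^{O(1)}$, where the integral is over uniform points. The Gibbs variational principle given $(H^\circ,\sigma,z)$, and Jensen's inequality, now yield
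\[
\E\,\Xi+kN\,h(x_T|H,z)\le O(\log N).
\]
By concavity, $\E\log\det Q\le\log\det\E Q\le(k-1)\log(1-p)+\log k+O_k(\eps)$. The planted terms change $\E X/N$ by $O(k\eps)$. Divide by $kN$, and let $N\to\infty$, then $\eps\to0$, then $k\to\infty$.
\end{proof}

We now fix a marginal resting sequence at $(\beta,1)$ with plateau $p\ge q_0$. Set
\[
\hat\rho=D(p)/\beta_0,\qquad \rho=p+\hat\rho,\qquad \theta=\theta_\rho(p).
\]
Let $m$ be $m^n_T$, multiplied by a deterministic factor tending to one so that $|\sm|^2=p$. We shall build a state on $\Sp(\rho)$, at inverse temperature $\beta_0$, with the same center $m$. Below, $o(1)$ refers to the limits $N\to\infty$, $n\to\infty$, $T\to\infty$ and $L\to\infty$, taken in this order.

\emph{Step 1: an auxiliary model.}
Consider the unplanted model on $\Sp(\hat\rho)$ with mixture
\[
\hat\nu(s)=\nu(p+s)-\nu(p)-\nu'(p)s ,
\]
and mark its quantities with hats. Note that $\hat\nu(\hat\rho)=\theta$. For $b\le\beta_0$, all its resting sequences have plateau zero. Indeed, a positive plateau $s$ would have to be marginal. This would give $\rho=p+s+D(p+s)/b$, which is impossible because $D'>-\beta_0$. By Proposition \ref{prop:rest}(b), the homogeneous part of degree $\ell$ then has energy $b\hat\gamma_\ell^2\hat\rho^{\,\ell}$, and the total energy is $b\theta$.

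Start this model from a uniform point. Raise $b$ linearly from $0$ to $\beta_0$ during $[0,L]$, and then keep it constant. The total dissipation is bounded, so
\begin{equation}\label{eq:work}
\int_0^L\hat E(t)\,\dot b\,dt=\tfrac12\beta_0^2\theta+o(1).
\end{equation}
For the same reason there are times $t_L\in[L,2L]$ at which $I\to0$. Define the Lipschitz function
\[
\kappa(t)=\int_0^tb(s)\hat R(t,s)\big[\hat\nu''(\hat C(t,s))-\hat\nu''(0)\big]\,ds .
\]
By Lemma \ref{lem:resp}, the energy of degree $\ell$ equals $\ell\hat\gamma_\ell^2\int_0^tb\hat R\,\hat C^{\ell-1}ds$. All the $\hat\gamma_\ell$ are nonzero, so $\kappa$ is a linear combination of these energies. Locally uniformly in $t-t_L\ge0$, we thus have $\kappa(t)\to\beta_0\hat\nu'(\hat\rho)-\sqrt{\nu''(p)}$. Also $\hat\mu(t)\to\sqrt{\nu''(p)}+\beta_0\hat\nu'(\hat\rho)$, by Proposition \ref{prop:rest}(a). Hence
\begin{equation}\label{eq:kappa}
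\hat E(t)\to\beta_0\theta,\qquad \hat\mu(t)-\kappa(t)\to2\sqrt{\nu''(p)} .
\end{equation}

\emph{Step 2: the same run around $m$.}
Let $u_t$ be the run on $\Sp(\hat\rho)$, from an independent uniform point, with potential
\[
W_t(u)=b(t)\big[H(m+u)-H(m)-(\nabla H(m)+\kappa(t)m)\cdot u\big].
\]
We claim that its image is an isometric copy of the auxiliary run. Let $P$ be associated with the seeds used before this run. For $\su,\su'\in(1-P)\cH$,
\[
\ip{\varphi(\sm+\su)-\varphi(\sm)}{\varphi(\sm+\su')-\varphi(\sm)}=\hat\nu'(\ip\su{\su'}).
\]
By induction on the depth of the trees, the Hilbert space of the auxiliary model therefore embeds isometrically in $(1-P)\cH$. The embedding fixes the new seeds and sends $\hat U\hat\varphi(\su)$ to $U[\varphi(\sm+\su)-\varphi(\sm)]$. Let $\su_t$ be the embedded auxiliary run. By Lemma \ref{lem:resp},
\[
U^*\su_t=\int_0^tb(s)\hat R(t,s)\big[\varphi(\sm+\su_s)-\varphi(\sm)\big]\,ds .
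\]
Using \eqref{eq:phi}--\eqref{eq:grad}, we get
\begin{equation}\label{eq:band}
\sH(\sm+\su_t)=\sH(\sm)+\hat\sH(\su_t),\qquad \nabla\sH(\sm+\su_t)=\nabla\sH(\sm)+\nabla\hat\sH(\su_t)+\kappa(t)\sm .
\end{equation}
So $\su_t$ solves \eqref{eq:image} for the potential $W_t$, which proves the claim.

Given $(H,m)$, the second law for this run reads
\[
\frac{d}{dt}\Big[\frac{\E W_t(u_t)}N+h(u_t|H,m)\Big]\ge\frac{\E\,\partial_tW_t(u_t)}N .
\]
By \eqref{eq:band}, $\E W_t(u_t)/N\to b\hat E(t)$ and the right side tends to $\dot b\hat E(t)$. With $u=u_{t_L}$, \eqref{eq:work} and \eqref{eq:kappa} then give
\begin{equation}\label{eq:hu}
h(u|H,m)\ge\tfrac12\log\hat\rho-\tfrac12\beta_0^2\theta-o(1).
\end{equation}

Let $z=m+|g|u$, with $g$ an independent standard Gaussian vector, and let $x'=\sqrt\rho\,z/|z|$. The point $x'$ is admissible with image $\sm+\su_{t_L}$, and $\E|z|^2\to\rho$. Projection to the sphere does not increase relative entropy with respect to $N(0,\rho\,{\rm Id})$. Hence $h(x'|H)\ge h(z|H)-o(1)$. The free energy of $x'$ at $(\beta_0,\rho)$ is thus at least $\beta_0e+\beta_0^2\theta+h(z|H)-o(1)$. Combining this with \eqref{eq:hu},
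\begin{equation}\label{eq:info}
h(z|H)-h(u|H,m)\le F(x')-\cT_{\beta_0,\rho}(p,e)+o(1).
\end{equation}

\emph{Step 3: recovering $m$ from $z$.}
By \eqref{eq:band}, the path $\sz_t=\sm+\su_{t_L+t}$ solves
\[
d\sz_t=\beta_0\big[\nabla\sH(\sz_t)-\hat\mu\,\sz_t+\sw_t\big]dt+\sqrt2\,d\sB_t,\qquad \sw_t=(\hat\mu-\kappa)\sm-\nabla\sH(\sm).
\]
By \eqref{eq:kappa}, marginality and Proposition \ref{prop:rest}(b), $|\sw_t|=o(1)$ on bounded intervals. Pairing the drift with $\sz_t$ shows that $\hat\mu$ differs from the Lagrange multiplier of $\sz_t$ by $\ip{\sw_t}{\sz_t}/\rho$.

Let $x'_t$ be the Langevin run from $x'$ at $(\beta_0,\rho)$, and fix $T'$. When the two paths are driven by the same noise, Gronwall's lemma gives $|\sx'_{T'}-\sz_{T'}|=o(1)$. Put $\hat m=\E[x'_{T'}|H,x']$, which is a function of $(H,z)$. By Proposition \ref{prop:image} and \eqref{eq:clones},
\begin{equation}\label{eq:recover}
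\E|\hat m-m|^2=\hat c(2T')+o(1).
\end{equation}
Here $\hat c$ is the limiting correlation of the auxiliary model at $\beta_0$. It tends to zero at infinity by Step 1.

\emph{Step 4: conclusion.}
Given $H$, the vector $z$ depends on $(x^n,x^n_T)$ only through $m$. So the conditional mutual information of $x_T^n$ and $z$ is at most that of $m$ and $z$:
\[
h(x^n_T|H)-h(x^n_T|H,z)\le h(z|H)-h(u|H,m).
\]
Also $F(x^n)\le F(x_T^n)$, by \eqref{eq:second}. Apply Lemma \ref{lem:replica}, with \eqref{eq:recover} and $T'$ arbitrarily large, and then use \eqref{eq:info}. Up to an arbitrarily small error,
\begin{equation}\label{eq:transfer}
F(x^n)-\cT_{\beta,1}(p,e)\le F(x')-\cT_{\beta_0,\rho}(p,e).
\end{equation}

Since $\chi_*\le D$, we have $\rho=\rho_*(s)$ for some $s\ge p$. Recall that $e_*\le\hat e$. By \eqref{eq:dT}, the function $s\mapsto\cT_{\beta_0,\rho}(s,\hat e(s))$ is non-increasing. Lemma \ref{lem:shrink} therefore gives
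\[
\limsup_N[F(x')-F_0]\le\cT_{\beta_0,\rho}(p,\hat e(p))-\cT_0 .
\]
Inserting this in \eqref{eq:transfer} bounds the left side of \eqref{eq:free} by $\cT_{\beta,1}(p,e)+\beta_0(\hat e(p)-e)-\cT_0$. This equals the right side of \eqref{eq:free}. \qed

\end{document}
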